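\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\shF}{\mathcal{F}}
\newcommand{\shH}{\mathcal{H}}
\newcommand{\shI}{\mathcal{I}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cH}{\check{H}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\sh}{{\operatorname{sh}}}
\newcommand{\ra}{\rightarrow}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title[\v{C}ech cohomology and \'etale cohomology]
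{When \v{C}ech cohomology computes \'etale cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the quasicompact quasiseparated schemes, and the locally
noetherian schemes, on which \v{C}ech cohomology computes the \'etale
cohomology of all abelian sheaves. They are the paracompact ones on which the
fiber product of any two strict localizations is acyclic, and degree two
already decides the matter. Separatedness is not necessary, even for regular
noetherian surfaces. It becomes necessary after passing to the affine line over
the scheme. On an arbitrary quasicompact quasiseparated scheme, coverings in
two steps suffice in all degrees. The results hold for Deligne--Mumford stacks
as well.
\end{abstract}

\maketitle

\section*{Introduction}

Artin \cite{Artin} proved that the comparison maps for the \'etale topology
$$
\cH^p(X,\shF)\longrightarrow H^p(X,\shF)
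$$
are bijective for all abelian sheaves $\shF$ if $X$ is a noetherian scheme whose
finite subsets have affine open neighborhoods. Schr\"oer refined this degree by
degree: if subsets with at most $n$ elements have such neighborhoods, the maps
are bijective for $p\leq n$ (\cite{S03}, Theorem 2.1 and Corollary 2.2). His
application to the bigger Brauer group was later extended to all noetherian
schemes by Heinloth and Schr\"oer \cite{HS}, with a method that avoids cocycles.
As for the comparison itself, Schr\"oer \cite{S17,S17b} established the
Nisnevich analogue on quasicompact separated schemes, and conjectured the
\'etale statement for the same class.

All these conditions are merely sufficient, and concern quasicompact schemes. We
shall find the exact condition. Let us say that $X$ has \emph{acyclic joins} if
the fiber product of any two strict localizations of $X$ has strictly local
connected components. Call $X$ \emph{paracompact} if it is covered by
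quasicompact open subsets, each meeting only finitely many of the others. Suppose
that $X$ is quasicompact and quasiseparated, or locally noetherian. Our main
result, Theorem \ref{main}, is that \emph{the comparison maps are bijective for
all sheaves in all degrees if and only if they are so in degree two, and this
holds if and only if $X$ is paracompact with acyclic joins}. A locally noetherian
scheme is paracompact precisely if its irreducible components are quasicompact.

One ingredient is that separated schemes have acyclic joins, which accounts for
the conjecture mentioned above. It is then tempting to believe that a noetherian
scheme satisfies the comparison theorem if and only if it is separated. This is
false: \emph{there is a nonseparated regular noetherian surface on which all
comparison maps are bijective} (Theorem \ref{surface}). The correct statement
involves the affine line. If $X$ is quasiseparated, and is locally noetherian or
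a countable union of quasicompact open subsets, then \emph{$X$ is separated and
paracompact if and only if the comparison theorem holds on $\AA^1_X$} (Theorem
\ref{line}). For schemes locally of finite type over a noetherian ring one may
omit the affine line.

Where the comparison theorem fails, little is needed to repair it. On every
quasicompact quasiseparated scheme, cohomology in all degrees is computed by
first choosing a covering $U\ra X$, and then a covering of $U\times_XU$ (Theorem
\ref{twostep}).

Here is the plan. Section 1 contains the commutative algebra. In Section 2 we
state the criterion, for Deligne--Mumford stacks, and prove its sufficiency.
Necessity takes up the next two sections: in Section 3 we turn 2-cocycles into
paths in certain graphs, and in Section 4 we obstruct such paths by ramification.
Section 5 treats coverings in two steps, and Section 6 is devoted to the
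nonseparated surface.

\section{Joins of strictly local rings}

A ring is \emph{strictly local} if it is henselian local with separably closed
residue field. Connected spaces are nonempty, and quasifinite algebras are of
finite type. An integral algebra with connected spectrum over a strictly local
ring is strictly local, because it is the filtered union of its finite
subalgebras, and these have no nontrivial idempotents.

Call a diagram of rings $A\ra R\leftarrow B$ \emph{admissible} if each finite
subset of $R$ lies in a subring $R_0$ of the following kind: there are subrings
$A_0\subset A$ and $B_0\subset B$ mapping into $R_0$, such that $R_0$ is
quasifinite over $A_0$, quasifinite over $B_0$, and integral over
$A_0\otimes_\ZZ B_0$. Admissibility persists if we replace $R$ by an integral
$R$-algebra $R'$. Indeed, given finitely many elements of $R'$, choose $R_0$
containing the coefficients of integral equations for them, and adjoin them to
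the image of $R_0$.

\begin{theorem}\label{join}
Let $A\ra R\leftarrow B$ be admissible. If $A$ and $B$ are strictly local and
$\Spec(R)$ is connected, then $R$ is strictly local.
\end{theorem}

Artin \cite{Artin} treated two strict localizations of one ring. We follow his
plan, whose last step goes back to Schmidt \cite{Schmidt}. The next lemma
provides a substitute for the functions on a common affine neighborhood. In the
situation of the theorem, let $A',B'\subset R$ be the integral closures of $A,B$.
These rings are strictly local.

\begin{lemma}\label{separate}
Suppose $A'\neq R\neq B'$. For each finite subset $E\subset R$ there is an
$e\in R$ with $eE\subset\m_{B'}$ and $(1-e)E\subset\m_{A'}$.
\end{lemma}

\proof
Choose $A_0,R_0,B_0$ as above, with $E\subset R_0$ and with $R_0$ contained in
neither $A'$ nor $B'$. Let $A_1,B_1\subset R_0$ be the integral closures of
$A_0,B_0$. Consider the ideal
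$$
I=\{a\in A_1\mid \text{for each $r\in R_0$ there is an $n$ with $a^nr\in A_1$}\}
$$
and the analogous ideal $J\subset B_1$. Since $R_0\not\subset A'$, we have
$I\subset\m_{A'}$. Likewise $J\subset\m_{B'}$. By Zariski's Main Theorem
(\cite{Stacks}, Tag 00Q9), each prime of $R_0$ avoids some $a\in A_1$ with
$A_1[1/a]=R_0[1/a]$. Hence $IR_0=R_0=JR_0$. As $R_0$ is integral over the subring
$C$ generated by $A_1$ and $B_1$, lying-over gives $IC=C=JC$. So we may write
$$
1=a_1b_1+\ldots+a_sb_s,\qquad a_k\in I,\quad b_k\in J.
$$
Choose $n\geq 2$ with $a_k^{n-1}b_k\in A_1$ and $a_kb_k^{n-1}\in B_1$ for all $k$.
Hensel's Lemma yields $w_k\in\m_{A'}$ with $w_k-w_k^n=a_k$. Then
$$
a_kb_k=z_k-b_kw_k^n,\qquad\text{where } z_k=b_kw_k.
$$
The elements $w_k$ and $a_k$ differ by a unit of $A'$, so $b_kw_k^n\in a_kA'$. On
the other hand,
$$
z_k^n=b_k^{n-1}z_k-b_k(a_kb_k^{n-1}).
$$
This shows first that $z_k\in B'$, and then that $z_k^n\in b_kB'$. Thus
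$u=\sum z_k$ lies in the radical of $JB'$, and $u'=1-u$ lies in $IA'$. For large
$N$ we therefore have $u^NE\subset\m_{B'}$ and $u'^NE\subset\m_{A'}$. Both $u$ and
$u'$ lie in $A'\cap B'$, and $u^N+u'^N$ is a unit in $A'$ and in $B'$. Take
$e=u^N/(u^N+u'^N)$.
\qed

\medskip
We also need a standard form of Krasner's Lemma.

\begin{lemma}\label{krasner}
Let $L$ be a field, and $S\subset L$ a henselian local subring that is integrally
closed in $L$. Let $f,g\in L[T]$ be monic of degree $d\geq 1$. Suppose that
$0\neq a\in S$ and that $a^df(T/a)$ lies in $S[T]$, with discriminant
$\delta\neq 0$. If the coefficients of $f-g$ lie in $\delta^2\m_S$, then $f$ has a
root in $L$ if and only if $g$ has one.
\end{lemma}

\proof
Rescaling both polynomials, we may assume $a=1$. The discriminant of $g$ is
$\delta$ times a unit, so the situation is symmetric. Suppose $g(\theta)=0$. Then
$\theta\in S$ and $f(\theta)\in\delta^2\m_S$. Since $\delta\in fS[T]+f'S[T]$, it
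follows that $f'(\theta)$ divides $\delta$. Hence
$f(\theta)\in f'(\theta)^2\m_S$, and Newton's form of Hensel's Lemma gives a root
of $f$.
\qed

\medskip
\emph{Proof of Theorem \ref{join}:}
We first show that $R$ is local, and may assume $A'\neq R\neq B'$. Given $r\in R$,
apply Lemma \ref{separate} to $E=\{1,r\}$. Then $e$ is a unit in $A'$, and $1-e$
is a unit in $B'$, and $e(1-e)r\in\m_{A'}\cap\m_{B'}$. Choose $z\in\m_{A'}$ with
$z(1-z)=e(1-e)r$. Then $z$ is integral over $B'$, so $z\in B'$, and
$$
(e-z)(1-e-z)=e(1-e)(1-r).
$$
Both $1-z$ and $e-z$ are units in $A'$. One of $z$ and $1-e-z$ is a unit in $B'$,
because their sum is. Hence $r$ or $1-r$ is a unit in $R$, and $R$ is local.

A finite $R$-algebra is semilocal, hence a finite product of rings with connected
spectrum. The preceding paragraph applies to the factors and shows that they are
local. So $R$ is henselian.

To see that the residue field is separably closed, we may replace $R$ by this
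field, and again assume $A'\neq R\neq B'$. By Lemma \ref{separate}, $R$ is the
field of fractions of $A'$. Let $f\in R[T]$ be monic and separable of degree
$d\geq 2$, choose $a,\delta\in A'$ as in Lemma \ref{krasner}, and put $h=T^d-T$.
Apply Lemma \ref{separate} to the coefficients of $f-h$ and of $(f-h)/\delta^2$.
The monic polynomial $g=ef+(1-e)h$ is congruent to $h$ modulo $\m_{B'}$, so it has
a root in $B'$. It is congruent to $f$ modulo $\delta^2\m_{A'}$, so $f$ has a root
in $R$.
\qed

\section{The criterion}

From now on, a \emph{stack} is a Deligne--Mumford stack in the sense of
\cite{LMB}. Its diagonal is separated and quasicompact, hence quasiaffine
(\cite{LMB}, Lemme 4.2). All quasiseparated schemes and algebraic spaces are
stacks. Cohomology refers to the \'etale topology, and a \emph{covering} is a
surjective \'etale morphism from a scheme.

Fix a stack $X$. Unadorned products of $X$-schemes are formed over $X$. For
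$X$-schemes $Y$ and $P$, we write $Y(P)$ for the set of sections of
$Y\times P\ra P$. The strict localization at a geometric point $x$ is denoted by
$X_x$. A connected component of a quasicompact quasiseparated scheme is the
intersection of its open-and-closed neighborhoods, and we give it the scheme
structure of their inverse limit.

As in the introduction, $X$ has \emph{acyclic joins} if the connected components
of $X_x\times X_y$ are strictly local for all $x,y$. This is a two-point version
of the strong Cartan--Artin property of \cite{S17}. The stack $X$ is
\emph{paracompact} if it is the union of quasicompact open substacks, each
meeting only finitely many of the others. Let $\shH^q\shF$ be the presheaf
$U\mapsto H^q(U,\shF)$.

\begin{theorem}\label{main}
Let $X$ be a stack that is quasicompact or locally noetherian. Then the following
four conditions are equivalent:
\begin{enumerate}
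\item $\cH^p(X,\shH^q\shF)=0$ for all $p\geq 0$, $q>0$ and all abelian sheaves $\shF$.
\item $\cH^p(X,\shF)\ra H^p(X,\shF)$ is bijective for all $p\geq0$ and all abelian
sheaves $\shF$.
\item $\cH^2(X,\shF)\ra H^2(X,\shF)$ is surjective for each abelian sheaf $\shF$
that is annihilated by some prime number.
\item $X$ is paracompact and has acyclic joins.
\end{enumerate}
\end{theorem}

We shall refer to conditions (i)--(iv) for arbitrary stacks. The spectral sequence
$\cH^p(X,\shH^q\shF)\Rightarrow H^{p+q}(X,\shF)$ gives
(i)$\Rightarrow$(ii)$\Rightarrow$(iii). In this section we prove
(iv)$\Rightarrow$(i); the remaining implication is completed in Section
\ref{ramification}. First we record the main source of acyclic joins.

\begin{proposition}\label{separated}
Separated stacks have acyclic joins.
\end{proposition}

\proof
If $U_1,U_2$ are affine \'etale neighborhoods of $x,y$, then $U_1\times U_2$ is
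finite over $U_1\times_\ZZ U_2$, hence affine, and it is quasifinite over both
factors. Passing to the limit, we see that the rings of $X_x$, $X_x\times X_y$ and
$X_y$ form an admissible diagram. The ring of a connected component is a quotient
of the middle ring, so Theorem \ref{join} applies to it.
\qed

\medskip
Call a morphism of schemes $P\ra Y$ with connected domain \emph{small} if it
factors through a strictly local scheme.

\begin{lemma}\label{small}
Let $P$ be connected. A morphism $P\ra Y$ is small if and only if it lifts to
every covering of $Y$, and it then factors through a strict localization of $Y$.
If the identity of $P$ is small, then $P$ is strictly local.
\end{lemma}

\proof
Small morphisms lift, because coverings of strictly local schemes have sections.
Suppose that $P\ra Y$ factors through no strict localization. For each affine
\'etale $Y$-scheme $Y'$ there are only finitely many liftings $P\ra Y'$, since a
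lifting is determined by its value at one geometric point. A filtered inverse
limit of nonempty finite sets is nonempty. So each geometric point of $Y$ has an
\'etale neighborhood to which $P$ does not lift, and $P$ does not lift to their
disjoint union. For the last assertion, note that a retract of a strictly local
scheme is a closed subscheme of it.
\qed

\begin{lemma}\label{product}
Suppose $X$ has acyclic joins, and let $U_1,\ldots,U_m$ be \'etale $X$-schemes. A
morphism $P\ra U_1\times\ldots\times U_m$ with small projections is small.
\end{lemma}

\proof
By induction we may assume $m=2$. The morphism factors through some
$X_x\times X_y$, and then through one of its connected components.
\qed

\medskip
The following compactness argument is that of \cite{Artin}, Section 4 and
\cite{S03}, Proposition 2.6. It needs no assumption on $X$.

\begin{lemma}\label{compact}
Let $U_1,\ldots,U_m$ be affine \'etale $X$-schemes, and $Y\ra\prod U_i$ a covering.
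Suppose that each morphism $P\ra\prod U_i$ with small projections lifts to $Y$.
Then there are coverings $V_i\ra U_i$, with $V_i$ affine, such that
$\prod V_i\ra\prod U_i$ lifts to $Y$.
\end{lemma}

\proof
We prove the following by induction on $k=0,\ldots,m$. Given geometric points
$x_i$ of $U_i$ for $i>k$, there are affine coverings $V_i\ra U_i$ for $i\leq k$,
and affine \'etale neighborhoods $V_i\ra U_i$ of $x_i$ for $i>k$, whose product
lifts to $Y$.

Let $k=0$. Each connected component of $Z=\prod X_{x_i}$ lifts to $Y$. By the limit
theorem (\cite{EGA}, IV, 8.14.2), so does an open-and-closed neighborhood. Finitely
many of these cover $Z$, and we may make them disjoint, so $Z$ lifts. A second
application of the limit theorem gives the $V_i$.

Let $k>0$. For each geometric point $x$ of $U_k$ the induction hypothesis, with
$x_k=x$, provides schemes $V_1^x,\ldots,V_m^x$. Choose finitely many $x$ such that
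the $V_k^x$ cover $U_k$. Let $V_k$ be their disjoint union, and for $i\neq k$ let
$V_i$ be the fiber product over $U_i$ of the corresponding $V_i^x$.
\qed

\begin{proposition}\label{sufficient}
Each paracompact stack with acyclic joins satisfies condition {\rm (i)}.
\end{proposition}

\proof
Let $U\ra X$ be a covering and $\beta\in H^q(U^{p+1},\shF)$, $q>0$. This class
vanishes on some covering $Y\ra U^{p+1}$. It suffices to find a covering $V\ra X$
and an $X$-morphism $V\ra U$ such that $V^{p+1}$ lifts to $Y$.

Write $X=\bigcup X_i$ as in the definition of paracompactness, and choose affine
\'etale $U$-schemes $U_i$ with image $X_i$. For each tuple with
$U_{i_0}\times\ldots\times U_{i_p}$ nonempty, Lemmas \ref{product} and
\ref{compact} give coverings of the factors whose product lifts to $Y$. A fixed
index $i$ occurs in only finitely many such tuples. Let $V_i\ra U_i$ be a common
refinement of the resulting coverings of $U_i$, and put $V=\coprod V_i$.
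\qed

\section{Graphs and 2-cohomology}

In this section $X$ is an arbitrary stack. Let $U\ra X$ and $W\ra U^2$ be
coverings, where $U$ and $W$ are disjoint unions of affine schemes. Each
$X$-scheme $P$ yields a graph $W(P)\rightrightarrows U(P)$, with vertices $U(P)$
and edges $W(P)$. Paths may traverse edges in either direction.

Given a prime $\ell$, we call $P$ \emph{$\ell$-special} if it is connected and each
connected finite \'etale covering of $P$ has $\ell$-power degree. Over such schemes
one can count fixed points modulo $\ell$, as in Smith theory. This leads to the
following consequence of the comparison in degree two.

\begin{lemma}\label{path}
Suppose $X$ satisfies condition {\rm (iii)}. Given $U$, $W$ and $\ell$, there is a
covering $V\ra X$ and an $X$-morphism $\varphi:V\ra U$ with the following
property. For each $\ell$-special $X$-scheme $P$ and all $\sigma,\sigma'\in V(P)$,
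the vertices $\varphi\sigma$ and $\varphi\sigma'$ lie in the same connected
component of the graph $W(P)\rightrightarrows U(P)$.
\end{lemma}

\proof
For an \'etale $X$-scheme $Y$, let $\FF_\ell[Y]$ be the sheaf of $\FF_\ell$-vector
spaces freely generated by $Y$. The difference of the two projections is a map
$\partial:\FF_\ell[W]\ra\FF_\ell[U]$. Let $\shF$ be its kernel. The section
$k=[\pr_2]-[\pr_1]$ of $\FF_\ell[U]$ over $U^2$ is a \v{C}ech 1-cocycle. It takes
values in the subsheaf $\FF_\ell[W]/\shF$, because it lies in the image of
$\partial$ over $W$.

Embed $\FF_\ell[W]$ into an injective abelian sheaf $\shI$. Then $k$ defines a class
in $H^1(X,\shI/\shF)=H^2(X,\shF)$. By assumption, it comes from a 2-cocycle on some
refinement $\varphi:V\ra U$. The latter is the coboundary of some $b\in\shI(V^2)$.
The image of $b$ in $\shI/\shF$ is a 1-cocycle with the same cohomology class as
$\varphi^*k$. After refining $V$, these two differ by the coboundary of a 0-cochain
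that lifts to $\shI(V)$. Correcting $b$ accordingly, we obtain
$$
c\in\FF_\ell[W](V^2)\qquad\text{with}\qquad
\partial c=[\varphi\pr_2]-[\varphi\pr_1].
$$

Now let $P$ be $\ell$-special, and $Y\ra X$ separated and \'etale, for example $Y=U$
or $Y=W$. The sections of the inverse image of $\FF_\ell[Y]$ over $P$ are the
locally constant functions $Y\times P\ra\FF_\ell$ whose support is finite over $P$;
one checks this \'etale locally, where the support splits into sections. A basis is
given by the characteristic functions $1_Q$ of the connected open-and-closed
subschemes $Q\subset Y\times P$ that are finite over $P$. Let $\rho$ be the linear
map to the vector space with basis $Y(P)$ that keeps the $Q$ of degree one and
discards the others.

The map $\rho$ is natural in $Y$. Indeed, a morphism $h:Y\ra Y'$ sends $1_Q$ to
$\deg(Q/h(Q))\cdot 1_{h(Q)}$, and this vanishes if $h(Q)$ has degree one over $P$
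but $Q$ has not. Pulling back $c$ along $(\sigma,\sigma')$ and applying $\rho$, we
obtain a finite linear combination of edges with boundary
$[\varphi\sigma']-[\varphi\sigma]$. The coefficients of a boundary add up to zero on
each connected component of the graph, and the assertion follows.
\qed

\begin{proposition}\label{necessary}
Each stack satisfying condition {\rm (iii)} has acyclic joins.
\end{proposition}

\proof
Let $P$ be an $\ell$-special $X$-scheme, $U_1,U_2$ affine \'etale $X$-schemes, and
$u_i\in U_i(P)$ small. We first show that $(u_1,u_2):P\ra U_1\times U_2$ is small.

Complete $U_1,U_2$ to a covering $U=\coprod U_i$ by affine schemes. For
$u,u'\in U(P)$, write $u\sim u'$ if $(u,u')$ is small. This relation is symmetric.
It is also transitive: we have
$$
U_i\times U_j\times U_k=(U_i\times U_j)\times_{U_j}(U_j\times U_k),
$$
and Lemma \ref{product} applies over the affine scheme $U_j$, by Proposition
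\ref{separated}.

The sets $(U_i\times U_j)(P)$ are finite. By Lemma \ref{small}, there are affine
schemes $W_{ij}$ covering $U_i\times U_j$ to which only the small elements lift.
Put $W=\coprod W_{ij}$. Then the endpoints of each edge in $W(P)$ are related.
Choose $\varphi:V\ra U$ as in Lemma \ref{path}. For $i=1,2$, factor $u_i$ through a
strictly local scheme $S_i$, choose an element of $V(S_i)$, and let
$\sigma_i\in V(P)$ be its pullback. Then $u_i\sim\varphi\sigma_i$, because this pair
factors through $S_i$. The vertices $\varphi\sigma_1$ and $\varphi\sigma_2$ are
joined by a path, so $u_1\sim u_2$.

Now let $Z$ be a connected component of some $X_x\times X_y$. For each prime $\ell$,
an $\ell$-Sylow subgroup of $\pi_1(Z)$ defines an inverse limit $Z_\ell\ra Z$ of
connected finite \'etale coverings, and $Z_\ell$ is $\ell$-special. We have
$Z=\varprojlim Y$, where $Y$ runs through the open-and-closed neighborhoods of the
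image of $Z$ in the products $U_1\times U_2$ of affine \'etale neighborhoods of $x$
and $y$. By the first part of the proof, all the morphisms $Z_\ell\ra Y$ are small.
Each covering of $Z$ is refined by the pullback of a covering of some $Y$
(\cite{EGA}, IV, 8.8.2, 8.10.5 and 17.7.8). Hence $Z_\ell\ra Z$ lifts to every
covering of $Z$.

Applied to finite Galois coverings, this shows that the $\ell$-Sylow subgroup is
trivial. Since $\ell$ is arbitrary, $\pi_1(Z)$ is trivial and $Z_\ell=Z$. By Lemma
\ref{small}, the scheme $Z$ is strictly local.
\qed

\section{Ramification at infinity}\label{ramification}

Here we finish the proof of Theorem \ref{main}, and clarify the role of
separatedness. Call a stack \emph{$\sigma$-quasicompact} if it is a countable union
of quasicompact open substacks.

\begin{theorem}\label{line}
Let $X$ be a stack that is $\sigma$-quasicompact or locally noetherian. Each of the
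conditions {\rm (i), (ii), (iii)} holds for $\AA^1_X$ if and only if $X$ is
separated and paracompact.
\end{theorem}

Both proofs rest on coverings that ramify along given valuations. A \emph{test
valuation} on a stack $X$ is a morphism $\Spec(O)\ra X$, where $O$ is a strictly
local valuation ring whose value group is a lexicographic product
$\Gamma\times\ZZ$, and either $\Gamma=0$ or some global function on $X$ has value
$(0,1)$. Let $K$ be the field of fractions of $O$, and $\bar K$ an algebraic
closure. The valuation extends uniquely to a valuation $v$ of $\bar K$, with
valuation ring $\bar O$. We write $\nu:\bar K^\times\ra\QQ$ for the second
coordinate of $v$. Taking norms, one sees that $\nu(L^\times)\subset\frac1d\ZZ$ if
$[L:K]=d$.

A morphism $\Spec(O_0)\ra X$ from a discrete valuation ring gives a test valuation
on $X$ by strict henselization. If $O_0$ is an arbitrary valuation ring, with
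valuation $v_0$, we get a test valuation on $\AA^1_X$ by setting
$v(\sum c_iT^i)=\min(v_0(c_i),i)$ and passing to the strict henselization. In both
cases $O$ dominates $O_0$.

\begin{lemma}\label{ramified}
Fix a test valuation on $X$, a quasicompact \'etale $X$-scheme $Y$, and an integer
$m\geq 1$. Suppose that $g\in Y(\bar K)$ does not extend to a morphism of schemes
$\Spec(\bar O)\ra Y$. Then there is a covering $W\ra Y$ such that
$1/m\in\nu(L^\times)$ for each field $K\subset L\subset\bar K$ for which $g$ comes
from $W(L)$.
\end{lemma}

\proof
Cover $Y$ by finitely many affine open subsets. Those not containing the image of
$g$ need no modification, so we may assume that $Y$ is affine. Then there is a
function $f$ on $Y$ with $v(f)<0$ at $g$. We may assume $\nu(f)\neq 0$: otherwise
the first coordinate of $v(f)$ is negative, and we multiply $f$ by a function of
value $(0,1)$. Write $\nu(f)=r/r'$ with integers $r>0$ and $r'\neq 0$, and put
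$N=2mr$. Let $W$ be the disjoint union of the \'etale loci of the three $Y$-schemes
$$
w^N=f,\qquad w^N=f-1,\qquad w^N-w=f.
$$
The first two cover the points where $N$ is invertible, and the third covers the
remaining ones. A point over $g$ has $Nv(w)=v(f)$, hence $\nu(w)=1/(2mr')$.
\qed

\begin{proposition}\label{sequence}
Suppose $X$ satisfies condition {\rm (iii)}. Let $\Spec(O_n)\ra X$, $n\geq 1$ be
test valuations sending the generic points into a fixed quasicompact open substack
$X_0$, and the closed points to $y_n$. Then some quasicompact open substack contains
$y_n$ for infinitely many $n$.
\end{proposition}

\proof
Suppose not. Choose a covering $U=\coprod U_i$ by affine schemes. For each pair
$(i,j)$ there are only finitely many $n$ with $y_n$ in the image of
$U_i\amalg U_j$. For each such $n$, apply Lemma \ref{ramified} with $m=2^n$ to the
finitely many elements of $(U_i\times U_j)(\bar K_n)$ that do not extend. Let
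$W_{ij}\ra U_i\times U_j$ be a common refinement of the resulting coverings, with
$W_{ij}$ affine. Put $W=\coprod W_{ij}$, and choose $\varphi:V\ra U$ as in Lemma
\ref{path} for $\ell=2$.

Let $V_0\subset V$ be a quasicompact open subset whose image contains $X_0$, and let
$d$ bound the cardinality of the geometric fibers of $V_0\ra X$. Fix $n$ so large
that $2^n>d$, and that $y_n$ lies in the image of none of the finitely many $U_i$
meeting $\varphi(V_0)$. There is a separable extension
$K_n\subset K'\subset\bar K_n$ of degree $d'\leq d$ with an element
$\sigma'\in V_0(K')$. Let $L$ be the separable extension of $K'$ defined by a
2-Sylow subgroup of its absolute Galois group. Then $\Spec(L)$ is 2-special, and
$\nu(L^\times)\subset\frac1{d'}\ZZ_{(2)}$ does not contain $2^{-n}$. Since $O_n$ is
strictly local, there is also an element $\sigma\in V(O_n)$.

Call a vertex $u\in U_i(L)$ \emph{integral} if its image in $U_i(\bar K_n)$ comes
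from $U_i(\bar O_n)$. In that case $y_n$ lies in the image of $U_i$. So
$\varphi\sigma$ is integral and $\varphi\sigma'$ is not. By Lemma \ref{path}, some
edge in $W(L)$ joins an integral vertex $u\in U_i(L)$ to a nonintegral vertex
$u'\in U_j(L)$. By the choice of $W_{ij}$ and $W_{ji}$, the pair $(u,u')$ extends to
a morphism $\Spec(\bar O_n)\ra U_i\times U_j$. As $U_i$ is separated, its first
projection is the given extension of $u$. Hence it lies over the given morphism
$\Spec(\bar O_n)\ra X$. Its second projection shows that $u'$ is integral, a
contradiction.
\qed

\begin{lemma}\label{topology}
Let $X$ be $\sigma$-quasicompact or locally noetherian. If each quasicompact open
substack has quasicompact closure, then $X$ is paracompact. Otherwise, there is a
quasicompact open substack $X_0$ and a sequence of morphisms to $X$ from spectra of
valuation rings, sending the generic points into $X_0$, such that each quasicompact
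open substack receives only finitely many of the closed points. In the locally
noetherian case the valuations can be chosen discrete.
\end{lemma}

\proof
In the first case, choose nonempty quasicompact open substacks $X_n$ with
$\overline{X_n}\subset X_{n+1}$. If $X$ is $\sigma$-quasicompact, we can arrange
that they exhaust $X$. If $X$ is locally noetherian, we may assume that it is
connected. Then they exhaust $X$ automatically, because the sequence becomes
stationary on each noetherian open substack, so its union is closed. Choose
quasicompact open substacks with
$X_n\setminus X_{n-1}\subset X_n'\subset X_n\setminus\overline{X_{n-2}}$, where terms
of negative index are empty. They cover $X$, and $X_n'$ is disjoint from $X_m'$ for
$m\geq n+2$.

In the second case, suppose that $\overline{X_0}$ is not quasicompact. Choose
quasicompact open substacks $X_0\subset X_1\subset\ldots$, exhausting $X$ if it is
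$\sigma$-quasicompact, together with points
$y_n\in\overline{X_0}\cap(X_n\setminus X_{n-1})$. The sequence $X_n$ becomes
stationary on each quasicompact open substack, which therefore contains only finitely
many $y_n$. Lift $y_n$ to an affine \'etale $X$-scheme. The lift lies in the closure
of the quasicompact preimage of $X_0$, hence is a specialization of a point of this
preimage. The specialization is realized by a valuation ring, and by a discrete one
in the noetherian case (\cite{EGA}, II, 7.1.4 and 7.1.9).
\qed

\medskip
In particular, a locally noetherian stack is paracompact if and only if its
irreducible components are quasicompact. Indeed, the closure of a quasicompact open
substack is a finite union of irreducible components; conversely, the open substacks
meeting a given irreducible component meet each other.

\medskip
\emph{Proof of Theorem \ref{main}:}
By Propositions \ref{sufficient} and \ref{necessary}, it remains to see that a
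locally noetherian stack satisfying (iii) is paracompact. If it were not, the
discrete valuations from Lemma \ref{topology} would give test valuations
contradicting Proposition \ref{sequence}.
\qed

\medskip
\emph{Proof of Theorem \ref{line}:}
If $X$ is separated and paracompact, so is $\AA^1_X$, and Propositions
\ref{separated} and \ref{sufficient} apply. Conversely, suppose that $\AA^1_X$
satisfies (iii). If $X$ were not paracompact, Lemma \ref{topology} would give test
valuations on $\AA^1_X$ contradicting Proposition \ref{sequence}.

To see that $X$ is separated, let $U_1,U_2$ be affine \'etale $X$-schemes. The
morphism $U_1\times U_2\ra U_1\times_\ZZ U_2$ is separated and of finite type, and we
check the valuative criterion of properness (\cite{EGA}, II, 7.3.8). Let $O_0$ be a
valuation ring with field of fractions $K_0$, and
$g_0:\Spec(K_0)\ra U_1\times U_2$ a morphism whose projections extend to $O_0$. The
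first projection gives a test valuation $O$ on $\AA^1_X$, and $g_0$ gives a
$K$-valued point $g$ of $\AA^1_{U_1\times U_2}$. The projections of $g$ to the
$\AA^1_{U_i}$ factor through $\Spec(O)$. By Proposition \ref{necessary} and Lemma
\ref{product}, $g$ is small, so it lifts to every covering. Since
$1/2\notin\nu(K^\times)$, Lemma \ref{ramified} shows that $g$ extends to $\bar O$.
Hence $g_0$ extends to $O_0=K_0\cap\bar O$.
\qed

\begin{corollary}\label{lft}
Let $X$ be a stack locally of finite type over a noetherian ring $R$. Then conditions
{\rm (i)--(iv)} hold if and only if $X$ is separated and its irreducible components
are quasicompact.
\end{corollary}

\proof
It only remains to deduce separatedness from (iv). Now
$U_1\times U_2\ra U_1\times_RU_2$ is a morphism of noetherian schemes, so the
valuative criterion may be checked on discrete valuation rings. These give test
valuations on $X$ itself, and the preceding argument applies with $X$ in place of
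$\AA^1_X$.
\qed

\medskip
For example, the comparison theorem holds on an infinite chain of projective lines.
It fails in degree two on the smooth toric surface whose fan has the maximal cones
spanned by $(n,1)$ and $(n+1,1)$, $n\in\ZZ$, although each finite subset of this
surface has an affine open neighborhood.

\section{Coverings in two steps}

By a \emph{two-step covering} of $X$ we mean an \'etale hypercovering $N_\bullet$
that equals its 1-coskeleton. It is given by a covering $U\ra X$, a covering
$W\ra U^2$, and a lifting $U\ra W$ of the diagonal. For $n\geq1$, the scheme $N_n$
parametrizes families of edges $w_{ij}\in W$, $0\leq i<j\leq n$, with matching
endpoints. For $W=U^2$ one recovers \v{C}ech cochains. On a general site, two-step
coverings compute cohomology up to degree two; see \cite{SGA4}, Expos\'e V, 7.4.1 and
compare \cite{Beke}. On the \'etale site they do much better:

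\begin{theorem}\label{twostep}
Let $X$ be a quasicompact stack, $\shF$ an abelian sheaf, and $p\geq 0$. Each class
in $H^p(X,\shF)$ is represented by a cocycle in $\shF(N_p)$ for some two-step
covering $N_\bullet$. A cocycle representing zero becomes a coboundary on some
two-step covering $N'_\bullet\ra N_\bullet$.
\end{theorem}

\proof
By Verdier's theorem (loc.\ cit.), both statements hold with arbitrary
hypercoverings. A morphism to a two-step covering is determined by, and extends from,
its 1-truncation. So it suffices to find, for each hypercovering $M_\bullet$ and each
$n\geq 1$, a two-step covering with a morphism of truncations
$h:N_{\leq n}\ra M_{\leq n}$. We do this by induction on $n$, keeping $U$ and $W$
affine. For $n=1$, take an affine \'etale $M_0$-scheme $U$ covering $X$. Let $W$ be
the disjoint union of $U$ with an affine scheme that is \'etale over
$M_1\times_{M_0^2}U^2$ and covers $U^2$.

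Suppose that $n\geq 2$ and that $h$ is given in degrees $<n$. The covering
$M_n\ra(\operatorname{cosk}_{n-1}M)_n$ pulls back to a covering $Y\ra N_n$. Since the
diagonal of $U^2$ is open and closed, $N_n$ is open and closed in $W^m$, where
$m=\binom{n+1}{2}$. We extend $Y$ to a covering of $W^m$ by adding the complement of
$N_n$.

The scheme $N_n$ arises from $W\times_U\ldots\times_UW$, which parametrizes the edges
$w_{0j}$, by repeatedly forming the fiber product with $W$ over $U^2$. The schemes
$U$ and $U^2$ are quasiaffine, so they have acyclic joins. By Lemma \ref{product}, a
morphism $P\ra N_n$ is small if its $m$ projections to $W$ are small. Thus Lemma
\ref{compact} gives an affine covering $W_1\ra W$ such that $W_1^m$ lifts to $Y$. Put
$$
U'=U\times_WW_1,\qquad W'=U'\times_UW_1\times_UU'.
$$
With the evident morphism $U'\ra W'$, these affine schemes define a two-step covering
$N'_\bullet\ra N_\bullet$. The morphism $N'_n\ra N_n$ lifts to $Y$, which gives
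$h_n:N'_n\ra M_n$ compatible with the face maps $d_i$.

The degeneracies $s_i:N'_{n-1}\ra N'_n$ are open-and-closed embeddings. By the
simplicial identities, the morphisms $s_ih_{n-1}d_i$ on their images agree on overlaps
and are compatible with the face maps. Redefining $h_n$ by these morphisms on the
union of the images, we obtain the desired $N'_{\leq n}\ra M_{\leq n}$.
\qed

\section{A nonseparated regular surface}

We now show that the affine line in Theorem \ref{line} and the ground ring in
Corollary \ref{lft} cannot be omitted.

\begin{theorem}\label{surface}
There is an integral regular noetherian scheme $X$ of dimension two that is not
separated, such that $\cH^p(X,\shF)\ra H^p(X,\shF)$ is bijective for all $p\geq 0$
and all abelian sheaves $\shF$.
\end{theorem}

The surface will have two closed points, which are the centers of one nondiscrete
valuation. Let $\kappa=\QQ(b_1,b_2,\ldots)$ be a rational function field in countably
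many variables, and put
$$
K=\kappa(t,z),\qquad B=\kappa[t,z]_{(t,z)}.
$$
Let $K_B\supset\bar\kappa(t,z)$ be the field of fractions of $B^\sh$. Write $\KK$ for
the completion of the Puiseux field $\bigcup_N\bar\kappa((t^{1/N}))$, with valuation
$v(t)=1$, and $D\subset\KK$ for the closure of $\bigcup_Nt\,\QQ[t^{1/N}]$. For
$\zeta\in D$, a subscript $\zeta$ indicates the substitution $z\mapsto\zeta$.

\begin{lemma}\label{baire}
There is a $\zeta\in D$ with the following two properties.
\begin{itemize}
\item[(a)] The closure of $\QQ[t^{\pm1},\zeta]$ contains $t^{1/m}$ for all $m\geq 1$.
\item[(b)] Let $m\geq 1$, and let $f\in\kappa[t,z][T]$ be monic of degree $d\geq 1$
with nonzero discriminant. Then there is a monic $f_1\in\kappa[t^{\pm1},z][T]$ of
degree $d$ and a $\beta\in\kappa[t,z]$ such that $v(\beta_\zeta)$ is an integer
$\geq m$, the coefficients of $(f-f_1)_\zeta$ have value $\geq v(\beta_\zeta)$, and
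each monic polynomial of degree $d$ in $f_1+\beta B[T]$ has a root in $K_B$.
\end{itemize}
\end{lemma}

\proof
Property (b) for fixed $f$ and $m$ is an open condition on $\zeta$. So is the
condition that some element of $\QQ[t^{\pm1},\zeta]$ approximates $t^{1/m}$ to a given
integral order. By Baire's Theorem, it suffices to show that these countably many open
subsets of $D$ are dense.

Let $\zeta_1\in t\,\QQ[t^{1/N}]$, where we are free to replace $N$ by a multiple, and
consider $\zeta_0=\zeta_1+t^{M+1/N}$ for a large integer $M$. The conjugates of
$\zeta_0$ under the $N$-th roots of unity are distinct. Hence
$1,\zeta_0,\ldots,\zeta_0^{N-1}$ is a basis of $k((t^{1/N}))$ over $k((t))$, for each
subfield $k\subset\bar\kappa$. Taking $k=\QQ$, we see that $t^{1/N}$ lies in the
closure of $\QQ[t^{\pm1},\zeta_0]$. This settles (a).

For (b), we may discard finitely many $\zeta_1$ and assume that $f_{\zeta_1}$ is
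separable. By Puiseux's Theorem, we may assume that it splits over
$\bar\kappa[[t^{1/N}]]$. For large $M$, Hensel's Lemma shows that $f_{\zeta_0}$ also
has $d$ distinct roots in this ring. Write them as
$$
\theta_i=\sum_{j=0}^{N-1}c_{ij}\zeta_0^j,\qquad c_{ij}\in t^{-e}\bar\kappa[[t]],
$$
for some integer $e\geq 0$. Let $\rho_i\in t^{-e}\bar\kappa[t,z]$ arise from
$\sum c_{ij}z^j$ by truncating the $c_{ij}$ at order $n$. The group
$\Gal(\bar\kappa/\kappa)$ fixes $\zeta_0$ and permutes the $\theta_i$, so it permutes
the $\rho_i$ in the same way. Thus $f_1=\prod(T-\rho_i)$ has coefficients in
$\kappa[t^{\pm1},z]$.

Let $\delta\in\kappa[t,z]$ be the discriminant of $\prod(T-t^e\rho_i)$, and put
$\beta=t^m\delta^{2N}$. As $n$ grows, $(f_1)_{\zeta_0}$ tends to $f_{\zeta_0}$, whereas
$v(\delta_{\zeta_0})$ is eventually a constant in $\frac1N\ZZ_{\geq0}$. So for large
$n$ the two conditions on values hold at $\zeta_0$. The condition on roots follows from
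Lemma \ref{krasner}, applied to $B^\sh\subset K_B$ and the polynomial $f_1$, with
$a=t^e$.
\qed

\medskip
Fix such a $\zeta$. It is transcendental over $\bar\kappa((t))$ by (a), because finite
extensions of this field are complete and discretely valued. So $z\mapsto\zeta$ embeds
$K$ into $\KK$. The resulting valuation ring $O\subset K$ dominates $B$, and its values
are rational numbers.

\begin{lemma}\label{second}
There is a two-dimensional regular local ring $A\subset O$ with field of fractions $K$
and $t\in\m_A$, such that
$$
O^\times=A^\times B^\times,\qquad O=A+gB\quad\text{for all $g\in O^\times$},
$$
and $K=A+B[1/t]=A[1/t]+B$.
\end{lemma}

\proof
Put $\kappa_n=\QQ(b_1,\ldots,b_n)$ and $K_n=\kappa_n(t,z)$. Since $\zeta$ has rational
coefficients, $O\cap K_n$ has residue field $\kappa_n$. Choose a sequence $(g_n,h_n)$,
$n\geq 1$, running through all of the countable set $O^\times\times O$. By inserting
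copies of $(1,0)$, we achieve $g_n,h_n\in K_{n-1}$. Define
$$
a_n=h_n-g_nb_n.
$$
Then $K_n=K_{n-1}(a_n)$, so $t,z,a_1,a_2,\ldots$ are algebraically independent and
generate $K$. The residue class of $a_n$ lies in $\kappa_n$ and is transcendental over
$\kappa_{n-1}$. Hence the field $\kappa'=\QQ(a_1,a_2,\ldots)$ is contained in $O$, and
so is $A=\kappa'[t,z]_{(t,z)}$. The equations $h_n=a_n+g_nb_n$ give $O=A+gB$, and those
with $h_n=0$ give $O^\times=A^\times B^\times$.

The closure of $\kappa'[t^q\mid q\in\QQ]$ in $\KK$ is a field, since each nonzero
element has the form $\lambda t^q(1-\epsilon)$ with $\lambda\in\kappa'$ and
$v(\epsilon)>0$. This field contains $\kappa'$, $t$ and $\zeta$, hence $K$. By (a), the
ring $A[1/t]$ is therefore dense in $K$. Thus $K=A[1/t]+O=A[1/t]+B$. The same argument
with $\kappa$ gives $K=A+B[1/t]$.
\qed

\medskip
\emph{Proof of Theorem \ref{surface}:}
Put $A_0=A\cap B[1/t]$ and $B_0=A[1/t]\cap B$. Then $A_0[1/t]=B_0[1/t]$, and we define
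$X$ by gluing $\Spec(A_0)$ and $\Spec(B_0)$ along the spectrum of this ring. The
inclusions $A_0,B_0\subset O$ give two morphisms $\Spec(O)\ra X$ that agree at the
generic point. They differ because $v(t)>0$, so $X$ is not separated.

Next we determine the local structure. Write $R_1=A$, $R_2=B[1/t]$ and
$S_i=A_0\cap R_i^\times$. Given $r\in K$, choose $0\neq b\in B$ with $br\in B$, and
integers $n\geq 1$ and $j$ with $b^n/t^j\in O^\times=A^\times B^\times$. Multiplying
$b^n/t^j$ by a unit of $B$, we get an $s_1\in S_1$ with $s_1r\in R_2$. Exchanging $A$
and $B$ and then multiplying by a power of $t$, we get an $s_2\in S_2$ with
$s_2r\in R_1$. It follows that
$$
R_i=S_i^{-1}A_0\qquad\text{and}\qquad R_1\otimes_{A_0}R_2=K.
$$
Any two elements $s_1\in S_1$, $s_2\in S_2$ generate the unit ideal of $A_0$. To see
this, write $1/(s_1s_2)=r_1+r_2$ with $r_i\in R_i$. Then $s_1r_1=1/s_2-s_1r_2$ and
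$s_2r_2=1/s_1-s_2r_1$ lie in $A_0$, and $1=s_2(s_1r_1)+s_1(s_2r_2)$. Consequently each
prime of $A_0$ avoids $S_1$ or $S_2$, and $A_0\ra R_1\times R_2$ is faithfully flat.
Thus $A_0$ is noetherian, and its local rings are those of $A$ and $B[1/t]$. The same
applies to $B_0$. So $X$ is integral, regular and noetherian of dimension two. It is
the union of $\Spec(A)$ and $\Spec(B)$, and $\Spec(A)\times\Spec(B)=\Spec(K)$.

By Theorem \ref{main}, it remains to check that $X$ has acyclic joins. For geometric
points in a common affine open subset this is Proposition \ref{separated}. So let $x$
lie in $\Spec(A)$ and $y$ in $\Spec(B)$. Then $X_x\times X_y$ is the spectrum of an
ind-\'etale $K$-algebra, and each connected component is the spectrum of an algebraic
field extension $K\subset L$. Specialization maps $X_x\ra\Spec(A^\sh)$ and
$X_y\ra\Spec(B^\sh)$ yield embeddings $A^\sh\subset L$ over $A$ and $K_B\subset L$ over
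$K$. We claim that $L$ is algebraically closed.

A finite Galois extension of $K$ is generated by a root of an irreducible monic
polynomial $f\in\kappa[t,z][T]$, and it suffices to find a root of $f$ in $L$. Let $d$
be its degree. Apply Lemma \ref{krasner} to the integral closure of $A^\sh$ in $L$. We
obtain a nonzero $\alpha\in\m_A$ such that $f$ has a root in $L$ as soon as some monic
polynomial of degree $d$ in $f+\alpha A[T]$ has one. Replacing $\alpha$ by a power, we
may assume that $m=v(\alpha)$ is a positive integer. Choose $f_1$ and $\beta$ as in
Lemma \ref{baire}, and multiply $\alpha$ by a power of $t$ to achieve
$v(\alpha)=v(\beta)$. Lemma \ref{second} gives $\beta O=\alpha A+\beta B$. Hence
$f-f_1=\alpha f_A+\beta f_B$, with polynomials $f_A\in A[T]$ and $f_B\in B[T]$ of degree
$<d$. The monic polynomial
$$
f-\alpha f_A=f_1+\beta f_B
$$
has a root in $K_B\subset L$. So $f$ has a root in $L$.
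\qed

\begin{remark}
Some finiteness assumption is needed in Theorem \ref{main}. Take the spectrum of a
valuation ring of rank one with algebraically closed field of fractions, and glue
infinitely many copies along the generic point. The copies form a covering that refines
all others, and their finite intersections are strictly local. So this scheme satisfies
(i) without being paracompact. For arbitrary stacks we have shown
(iv)$\Rightarrow$(i)$\Rightarrow$(ii)$\Rightarrow$(iii), and that (iii) forces acyclic
joins. Our arguments leave the following open.
\end{remark}

\begin{question}
Does (iii) imply (ii) for stacks that are neither quasicompact nor locally noetherian?
\end{question}

\end{document}
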